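# Mobility Edge and Extended Fractons on Percolation Clusters of the Bethe Lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the frequency scale of the localization–delocalization transition for vibrations of infinite percolation clusters on the Bethe lattice. We prove that the mobility edge lies between two constant multiples of $(p-p_c)^{3/2}$, and that the fracton–phonon crossover occurs on the same scale. Above this scale the modes are exponentially and dynamically localized. Below it the absolutely continuous spectrum fills the frequency axis up to a set of bounded logarithmic measure, and it reaches into the fracton side of the crossover. This establishes, in mean-field geometry, the scaling law that Kantelhardt, Bunde and Schweitzer proposed from simulations in three dimensions.

---

Diluting an elastic network until it is barely connected changes its low-frequency dynamics. At the percolation threshold the clusters are fractal, and sound waves give way to the fractons of Alexander and Orbach [1]. Slightly above the threshold both kinds of excitation occur. They are separated by the fracton–phonon crossover (FPC) at $\omega_\xi\sim(p-p_c)^{d_w\nu/2}$, where $d_w$ is the walk dimension and $\nu$ the correlation length exponent; see [2] for a review.

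Where localization sets in is a separate question. Kantelhardt, Bunde and Schweitzer [3] located the localization–delocalization transition (LDT) on the cubic lattice numerically. Their data suggest $\omega_c\approx4.5\,\omega_\xi$, so that the two frequencies share an exponent and some fractons are extended. On the rigorous side, the diffusion exponents are known on trees, at the threshold [4] and just above it [5]. For the Anderson model with a continuous potential there is a detailed theory on trees [6,7], and proofs of localization in $d=2$ and of delocalization in $d\ge3$ have been announced [8]. For the adjacency matrix of a random tree, absolutely continuous spectrum was found in [9] when the tree is nearly regular, and recent preprints study the threshold at which it appears [10]. To our knowledge, the exponent of $\omega_c$ has not been established for any percolation model.

In this Letter we establish it on the Bethe lattice, where the mean-field values $d_w=6$ and $\nu=1/2$ predict the exponent $3/2$. We prove that (*i*) the FPC and the LDT both occur at frequencies of order $(p-p_c)^{3/2}$, without logarithmic corrections, and (*ii*) extended modes persist beyond the midpoint of the crossover, in a sense defined below. The cubic and square lattices are not treated.

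Each site of the tree with coordination number $K+1\ge3$ is occupied independently with probability $p$. We write $m=Kp=1+\epsilon$, so that $\epsilon=(p-p_c)/p_c$. With unit masses and scalar springs the vibration equation is

$$
(Lu)_x:=\sum_{y\sim x,\ y\text{ occupied}}(u_x-u_y)=\lambda u_x,\qquad \lambda=\omega^2, \tag{1}
$$

and $0\le L\le D:=2K+2$. The origin $o$ is conditioned to be occupied, and $|y|$ is the graph distance from it. Positive constants $c,C$, and those implicit in $\asymp$ and $O(1)$, depend only on $K$ unless stated otherwise. We use standard facts on trees and electrical networks from [11], and on spectral measures from [12].

A *branch* consists of an occupied site $v$ and the part of its cluster that lies beyond it, as seen from a neighbor called its parent. It is a Galton–Watson tree with mean offspring $m$. Let $L_v$ be its vibration operator when $v$ is tied by a spring to the clamped parent. Put $g_v(z)=(L_v-z)^{-1}_{vv}$ and $Y_v=g_v-1$, with $Y_v=0$ for vacant sites. The usual recursion [13] reads

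$$
g_v=\frac1{1-M_v},\qquad M_v=z+\sum_{x\text{ child of }v}Y_x. \tag{2}
$$

The resolvent $G$ of $L$ has $G_{oo}=-1/M_o$, where the sum includes all $K+1$ neighbors. We define

$$
\Sigma=\{\lambda:\ \mathbb P(\operatorname{Im}g(\lambda+i0)>0)>0\},\qquad \omega_c^2=\operatorname{ess\,sup}\Sigma .
$$

For almost every $\lambda$, Eq. (2) gives $\operatorname{Im}g_v=|g_v|^2\sum_x\operatorname{Im}Y_x$ with $g_v\neq0$. Hence $\mathbb P(\operatorname{Im}g=0)$ is a fixed point of the offspring generating function, and equals either one or the extinction probability. By Fubini's theorem, $\Sigma$ is almost surely an essential support of the absolutely continuous spectrum of every infinite cluster. This is what we mean by extended modes. Localization is measured by the correlator

$$
Q_\lambda(x,y)=\sup_{|f|\le1}\big|\big(f(L)\,1_{(\lambda,\infty)}(L)\big)_{xy}\big|,
$$

which is zero unless $x$ and $y$ are in the same cluster.

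To define a wavelength we follow the static current. The conductance from the parent through $v$ to infinity is $\beta_v=-Y_v(0)$, where $z\to0$ from below. With $S_v=\sum_{x\text{ child of }v}\beta_x$, we have $g_v(0)=1/(1+S_v)$ and $\beta_v=g_v(0)S_v$. Join the roots $v_0,v_1$ of two independent branches by a bond. The conductance from infinity to infinity through this bond is

$$
\kappa=(1+1/S+1/S')^{-1}\le\min(\beta,\beta'),
$$

where primes refer to $v_0$. Continue $v_0,v_1$ to a ray by choosing the child $x$ of $v_k$ as $v_{k+1}$ with probability $\beta_x/S_{v_k}$. Write $\mathbb E_*[\,\cdot\,]=\mathbb E[\kappa\,\cdot\,]/\mathbb E\kappa$.

Under $\mathbb E_*$ the environment seen along the ray is stationary [14,15]. Indeed, if $\beta_0,\dots,\beta_K$ belong to the branches around a site, a passage from branch $i$ to branch $j$ has weight $\beta_i\beta_j/\sum_l\beta_l$. Summing over $i\ne j$ gives the value of $\kappa$ on the outgoing bond.

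The propagation constant per bond and its phase are

$$
w(z)=\mathbb E_*\log\frac{g_{v_1}(z)}{g_{v_1}(0)},\qquad \theta(\lambda)=\arg w(\lambda+i0)\in[0,\pi]. \tag{3}
$$

The function $w$ is analytic off $[0,\infty)$, is negative on the negative axis, and maps the upper half-plane into itself. Its imaginary part is the mean phase advance of a driven wave per bond. Its real part compares the amplitude of the wave with the static response.

**Theorem.** *For each $K\ge2$ and all sufficiently small $\epsilon>0$, the following hold.*

*(a) Crossover. For $0<\mu\le1$,*

$$
|w(-\mu)|\asymp\min(\mu\epsilon^{-2},\mu^{1/3}),\qquad
\int_0^\mu\theta(\lambda)\frac{d\lambda}{\lambda}=\frac{2\pi}3\log_+\frac{\mu}{\epsilon^3}+O(1). \tag{4}
$$

*(b) Localized fractons. For $C\epsilon^3\le\lambda\le1$ there is $C_\lambda<\infty$ such that, for all $n$,*

$$
\mathbb E\sum_{|y|=n}Q_\lambda(o,y)\le C_\lambda\,e^{-c\lambda^{1/3}n}. \tag{5}
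$$

*Almost surely the spectrum above $C\epsilon^3$ is pure point, with a complete set of exponentially decaying modes.*

*(c) Extended modes. Almost every $\lambda\in(0,4)$ with $\theta(\lambda)<\pi/2$ belongs to $\Sigma$, and*

$$
\int_{(0,\epsilon^3)\setminus\Sigma}\frac{d\lambda}{\lambda}\le C. \tag{6}
$$

*(d) Extended fractons. For each $\theta_0\in(0,\pi/2)$, the set $\Sigma\cap[c\epsilon^3,C\epsilon^3]$ has a subset of Lebesgue measure at least $c\epsilon^3$ on which $\theta>\theta_0$ and $\operatorname{Im}w\asymp\lambda^{1/3}$. Here the constants also depend on $\theta_0$.*

*In particular, by (b) and (c),*

$$
c\,(p-p_c)^{3/2}\le\omega_c\le C\,(p-p_c)^{3/2}. \tag{7}
$$

In mean-field geometry $n$ bonds correspond to a distance $\sqrt n$, so the characteristic length is $\Lambda(\omega)=|w(-\omega^2)|^{-1/2}$. Part (a) gives $\Lambda\asymp\epsilon/\omega$ below $\omega_\xi\asymp\epsilon^{3/2}$ and $\Lambda\asymp\omega^{-1/3}=\omega^{-2/d_w}$ above it. These are the two dispersion laws used in [3].

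The phase measures progress through the crossover without an arbitrary prefactor. The phonon law $w\propto z$ has $\theta=0$, and the fracton law $w\propto-(-z)^{1/3}$ has $\theta=2\pi/3$. By (a), these are the logarithmic averages of $\theta$ on the two sides. Part (d) gives extended modes beyond the midpoint $\pi/3$, at phases approaching three quarters of the fracton value.

We begin the proof with the wavelength. Let $V$ be the number of sites of a branch and $H$ its number of generations. For integers $1\le h\le1/\epsilon$,

$$
\mathbb P(H>h)\le\frac Ch,\qquad \mathbb E[V;H\le h]\le Ch,\qquad \mathbb P(h^2\le V\le2h^2)\ge\frac ch. \tag{8}
$$

The first bound is Kolmogorov's estimate at $p_c$, multiplied by $m^h\le e$. The second follows by summing the mean generation sizes. The third follows from Otter's formula, $\mathbb P(V=j)=j^{-1}\mathbb P(\mathrm{Bin}(Kj,p)=j-1)$, which is at least $cj^{-3/2}$ for $j\le2\epsilon^{-2}$. In particular, a branch is infinite with probability at most $C\epsilon$.

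Put $b=-Y(-\mu)$. This is the minimum of $\sum(\nabla u)^2+\mu\sum u^2$ on the branch, subject to $u=1$ at the parent. Choose a trial function that drops by $1/h$ on entering any site of the first $h$ generations that has a descendant $h$ generations further down, and is constant across all other bonds. It vanishes beyond generation $2h$, so Eq. (8) gives $\mathbb Eb\le C(h^{-2}+\mu h)$. Thus $\mathbb Eb\le C\mu^{2/3}$ for $\epsilon^3\le\mu\le1$, and $\mathbb E\beta\le C\epsilon^2$.

Conversely, let $W_x$ be the martingale limit of the normalized generation sizes below $x$. It has mean one and second moment at most $C/\epsilon$. The flow $m^{-k}W_x$ into sites at depth $k$ has mean strength one and mean energy at most $C\epsilon^{-2}$. Thomson's principle and the Cauchy–Schwarz inequality give $\mathbb E\beta\ge c\epsilon^2$. Moreover, $\mathbb E\beta^2\le\mathbb E(S-\beta)=\epsilon\,\mathbb E\beta$. Since $1/\kappa\le1/\beta+1/\beta'$,

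$$
(\mathbb E\beta)^4\le\mathbb E\kappa\;\mathbb E[\beta\beta'(\beta+\beta')]\le2\epsilon\,(\mathbb E\beta)^2\,\mathbb E\kappa .
$$

We have shown

$$
\mathbb E\beta\asymp\epsilon^2,\qquad \mathbb E\kappa\ge c\epsilon^3. \tag{9}
$$

For the fracton upper bound let $\epsilon^3\le\mu\le1$. Multiply $b/(1-b)=\mu+\sum b_x$ by $\beta/(1-\beta)=\sum\beta_x$ and average. With $\bar b=\mathbb E[\beta b]/\mathbb E\beta$, this yields

$$
\bar b^{\,2}\le\mathbb E[\beta b^2]/\mathbb E\beta\le\epsilon\bar b+m\mu+m^2\,\mathbb Eb .
$$

Hence $\bar b\le C\mu^{1/3}$. Using $-\log g(-\mu)\le Cb$ and $\kappa\le\beta\,1_{\{\beta'>0\}}$, we obtain $|w(-\mu)|\le C\epsilon\,\mathbb E[\beta b]/\mathbb E\kappa\le C\mu^{1/3}$.

For the phonon upper bound, write $G=G(0)$ in this paragraph and the next. We have $G_{v_0v_n}(z)=G_{v_0v_0}(z)\prod_{k=1}^ng_{v_k}(z)$. Jensen's inequality, applied to $G_{v_0v_n}(-\mu)=\int_0^\infty e^{-\mu t}(e^{-tL})_{v_0v_n}dt$, gives

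$$
\sum_{k=1}^n\log\frac{g_{v_k}(0)}{g_{v_k}(-\mu)}
\le\mu\sum_x\frac{G_{v_0x}G_{xv_n}}{G_{v_0v_n}}=\mu\sum_{k=0}^nT_k. \tag{10}
$$

Here $T_k$ is the sum of $G_{v_kx}^2/G_{v_kv_k}$ over the sites $x$ whose nearest point on the segment is $v_k$. The interior terms form a stationary sequence. Since $G_{oo}=1/\sum_l\beta_l$, their mean satisfies

$$
p(K+1)\,\mathbb E\kappa\;\mathbb E_*T_1=\mathbb E\sum_x\sum_{i\ne j}(\beta_iG_{ox})(\beta_jG_{ox}),
$$

where $i,j$ run over the conducting branches at $o$ that do not contain $x$.

The factor $\beta_iG_{ox}$ is the current entering branch $i$ when a unit current is injected at $x$. Exchange $o$ and $x$ by a lattice symmetry. The sum becomes the probability that two independent rays, drawn from the unit current out of $o$, separate somewhere. It is at most one and vanishes on finite clusters, so its mean is at most $C\epsilon$. Thus $\mathbb E_*T_1\le C\epsilon^{-2}$. Any given branch at $o$ has, independently and with positive probability, two conducting companions. The same bound therefore shows that the static response of a branch is almost surely square summable. The two end terms in Eq. (10) are then finite, and their laws do not depend on $n$. Dividing by $n$ and applying the ergodic theorem, we find

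$$
|w(-\mu)|\le C\mu\epsilon^{-2}. \tag{11}
$$

This agrees with the order $\epsilon^2$ of the random walk speed [5].

The lower bounds, and later localization, come from scattering by dangling ends. Condition a path $v_0,\dots,v_{n+1}$ to be occupied. Let $a_k$ be $z$ plus the sum of $Y$ over the neighbors of $v_k$ off the path. The $a_k$ are independent. Define

$$
\tau_a=\begin{pmatrix}1&a\\0&1\end{pmatrix},\quad
\Phi=\begin{pmatrix}1&0\\-1&1\end{pmatrix},\quad
h_n=\Phi\tau_{a_1}\cdots\Phi\tau_{a_n},\quad
\psi_n=\prod_{k=1}^ng_{v_k}.
$$

These matrices act on slopes $u_1/u_2$ as Möbius maps, and Eq. (2) becomes

$$
h_n\,(Y_{v_{n+1}},1)^T=\psi_n^{-1}\,(Y_{v_1},1)^T. \tag{12}
$$

Let $R$ be the resolvent of $L_{v_1}$, and $\tilde R$ the resolvent with $v_{n+1}$ clamped as well, both indexed along the path. Then $\psi_n=R_{1n}=\tilde R_{1n}(1+R_{n+1,n})$. Cramer's rule for the tridiagonal matrix with diagonal $2-a_k$ and off-diagonal entries $-1$ gives

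$$
\tilde R_{1n}\,\tau_1h_n\tau_{-1}=\begin{pmatrix}\tilde R_{1n}^2-\tilde R_{11}\tilde R_{nn}&\tilde R_{11}\\-\tilde R_{nn}&1\end{pmatrix}.
$$

Consequently,

$$
\|h_n\|\,|\psi_n|\le C\Gamma_n^3,\qquad
\Gamma_n=1+|\tilde R_{11}|+|\tilde R_{1n}|+|\tilde R_{nn}|+|R_{n+1,n}|. \tag{13}
$$

Following Furstenberg [16], and the quantitative use of his idea in [17], we consider the unitary representation $U(B)f=f\circ B^{-1}$ of $SL_2(\mathbb C)$ on $L^2(\mathbb C^2)$.

**Lemma 1.** *Let $\operatorname{Im}z>0$, $|z|\ge\epsilon^3$ and $s=\min(|z|,1)^{1/3}$. Then $\|\mathbb E\,U(h_n)\|\le Ce^{-csn}$. For $B_1,B_2\in SL_2(\mathbb C)$ independent of $h_n$, and $r>0$,*

$$
\mathbb P(\|B_1h_nB_2\|\le r)\le Cr^2e^{-csn}. \tag{14}
$$

*The same holds if a fixed set of sites farther than $n$ from $v_0$ is deleted from the side branches.*

*Proof.* We first show that if $|tt'B_{21}^2|>k^{-2}$ for a positive integer $k$, then

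$$
\big\|\tfrac14\big(1+U(\tau_t)\big)\,U(B)\,\big(1+U(\tau_{t'})\big)\big\|\le1-c/k^2. \tag{15}
$$

We can write $B=\tau_xJ\tau_y$, where $J$ acts on slopes by $\zeta\mapsto-1/(B_{21}^2\zeta)$. Translations commute, so we may take $B=J$. For a unit vector $f$ put $f'=U(J)f$, $\delta'=\|U(\tau_{t'})f-f\|$ and $\delta=\|U(\tau_t)f'-f'\|$.

Under the density $|f|^2$, the masses $q_j$ of the strips $j\le\operatorname{Re}(\zeta/t')<j+1$ satisfy $\sum|q_j-q_{j+1}|\le2\delta'$. Hence each $q_j\le\delta'$, and $\{|\zeta|<k|t'|\}$ has mass at most $2k\delta'$. The same argument for $f'$ bounds the mass of $\{|J\zeta|<k|t|\}$ by $2k\delta$. These two sets cover all slopes, so $\delta+\delta'\ge1/(2k)$. Two of the four unit vectors averaged in Eq. (15) are therefore at least $1/(4k)$ apart, which proves it.

Now set $\ell=\lfloor a|z|^{-1/3}\rfloor$, with $a$ a small constant. Suppose first that $\ell$ exceeds a large constant $\ell_0$. Call a branch *heavy* if $\ell^2\le V\le2\ell^2$ and $H\le A\ell$. By Eq. (8), for a large integer $A$ and $a\le1/A$, each off-path neighbor is vacant with probability at least $\alpha/\ell$ and carries a heavy branch with probability at least $\alpha/\ell$. Here $\alpha\in(0,1/4]$ is a constant.

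We may therefore sample each such neighbor as follows. With probability $\alpha/\ell$ it is *active*: we draw a heavy branch, and a fair coin decides whether to keep it or leave the site vacant. Otherwise we use the remaining law, which is bounded by twice the original law.

Divide the path into blocks of $3\ell$ sites. Call a block *good* if

- it has exactly two active neighbors, one in its first third and one in its last third, and
- its other side branches all have $H\le\ell$, with total volume at most $C\ell^2$.

By Eq. (8) and Markov's inequality, a block is good with probability at least $c$. This event does not involve the coins.

A finite branch with $|z|VH\le1/4$ moves almost rigidly. Its response $u$ to a unit displacement of the parent solves $u=1+zL_v^{-1}u$, and the entries of $L_v^{-1}$ lie in $[0,H]$. Thus $\|u-1\|_\infty\le1/3$. Since $Y=z\sum u_x$, we have $|Y-zV|\le|z|V/3$. For small $a$ this applies to every branch of a good block. In particular, its two heavy branches have $Y$-values $t,t'$ of modulus at least $2|z|\ell^2/3$.

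The product $B$ between the two active positions contains $j\in[\ell,3\ell]$ factors $\Phi$. Its translations satisfy $j\sum|a_k|\le C|z|\ell^3\le1/4$. Expanding in the $a_k$ gives

$$
|B_{21}+j|\le j\sum_{i\ge1}\Big(j\sum|a_k|\Big)^i\le j/3 .
$$

Hence $|tt'B_{21}^2|\ge c(|z|\ell^3)^2\ge c$. Averaging over the two coins and using Eq. (15), we see that the mean of $U$ over one block has norm at most $1-c$. The blocks are independent. The permitted deletions affect the events used above only in the last $O(1)$ blocks, which we discard.

If $\ell\le\ell_0$, then $|z|\ge c$. We use blocks of two sites, with a single leaf in place of a heavy branch. Now $B=\Phi$ and $|t|=|t'|=|z/(1-z)|\ge c$, so Eq. (15) applies whatever the other branches are.

Finally, let $f_r$ be the indicator of the ball of radius $r$ in $\mathbb C^2$. The inner product $\langle U(B)f_1,f_r\rangle$ is nonnegative, and equals $\|f_1\|^2$ when $\|B\|\le r$. Since $\|f_r\|=r^2\|f_1\|$, Eq. (14) follows. ∎

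We can now complete part (a). Put $\gamma(z)=-\mathbb E_*\log|g_{v_1}(z)|$, so that $\operatorname{Re}w=\gamma(0)-\gamma(z)$. Equation (9) gives $\gamma(0)\le\mathbb E[\beta'S]/\mathbb E\kappa\le C\epsilon$. Stationarity gives $n\gamma(z)=-\mathbb E_*\log|\psi_n|$. As $|\psi_n|\le1/\operatorname{Im}z$, we have $\gamma(z)\ge0$.

The mean number of occupied paths $v_1,\dots,v_{n+1}$ is $m^n$. If $|z|\ge C_1\epsilon^3$ with $C_1$ large, Eq. (14) shows that all of them have $\|h_n\|>e^{csn/4}$, with probability tending to one. Since $\Gamma_n\le1+4/\operatorname{Im}z$, Eq. (13) then gives $\gamma(z)\ge cs/4$. Therefore

$$
\operatorname{Re}w(z)\le C\epsilon\ \text{ for all }z,\qquad
\operatorname{Re}w(z)\le-c\min(|z|,1)^{1/3}\ \text{ for }|z|\ge C_1\epsilon^3. \tag{16}
$$

By continuity this includes the negative axis.

The Herglotz representation of $\log w$ [18] has density $\theta/\pi$, which equals one on the negative axis. Subtracting the representation of $\log z$ shows that $|w(-\mu)|/\mu$ increases as $\mu\downarrow0$. Its limit $F$ is finite by Eq. (11), and

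$$
\log\frac{w(z)}{Fz}=\frac1\pi\int_0^\infty\Big(\frac1{t-z}-\frac1t\Big)\theta(t)\,dt. \tag{17}
$$

Equation (16) and this monotonicity give the lower bounds on $|w(-\mu)|$ in Eq. (4), and $F\asymp\epsilon^{-2}$. At $z=-\mu$, Eq. (17) becomes

$$
\frac1\pi\int_0^\infty\frac{\mu}{t+\mu}\,\theta(t)\frac{dt}t=\frac23\log_+\frac\mu{\epsilon^3}+O(1). \tag{18}
$$

Replacing $\mu/(t+\mu)$ by $1_{\{t<\mu\}}$ changes the left side by at most $2\log2$. This proves (a).

We turn to localization. The disorder is discrete and the density of states has atoms, so the usual spectral averaging is unavailable. We show instead that spectral projections depend only weakly on distant sites. Let $\Pi_E=1_{(-\infty,E]}(L)$. Let $\Pi_E^{(n)}$ be the same projection after all sites with $|y|>n$ have been removed.

**Lemma 2.** *For $C\epsilon^3\le\lambda\le1$ and every $E\ge\lambda$,*

$$
\mathbb E\|(\Pi_E-\Pi_E^{(n)})\delta_o\|\le C_\lambda e^{-c\lambda^{1/3}n}.
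$$

*Proof.* Let $n\ge1$, and restore the sites at distance $n+1$ one at a time, in a fixed order. Restoring $v_{n+1}$ matters only if the path $o=v_0,\dots,v_{n+1}$ is occupied, and we condition on this. The operator changes by $\phi\phi^T$, where $\phi=\delta_{v_n}-\delta_{v_{n+1}}$. Let $G,G'$ be the resolvents before and after, at $z=E'+i\eta$ with $\lambda/2\le E'\le D$. We have

$$
G-G'=\frac{G\phi\,\phi^TG}{1+\phi^TG\phi},\qquad
\eta\|G\phi\|^2=\operatorname{Im}\phi^TG\phi\le|1+\phi^TG\phi| .
$$

Together with $\eta|G'_{oo}|\le1$, these give

$$
\eta^2\|(G-G')\delta_o\|^2\le\eta|G_{oo}-G'_{oo}|\le|M_o'/M_o-1|. \tag{19}
$$

The new leaf changes $Y_{v_{n+1}}$ from $0$ to $z/(1-z)$. Thus $M'_o$ and $M_o$ are the slopes of the two columns of

$$
t=\tau_{a_0}h_n\begin{pmatrix}1&0\\(1-z)/z&1\end{pmatrix}.
$$

As $\det t=1$, the right side of Eq. (19) equals $1/|t_{12}t_{21}|$.

Suppose $|\log\eta|\le\chi$, where $\chi\ge1$. Then $\log\|t\|\le Cn\chi$ in every configuration. Multiplying $t$ on both sides by diagonal matrices of determinant one, we can rescale $(t_{11},t_{22})$ by $(2^i,2^{-i})$ and $(t_{12},t_{21})$ by $(2^j,2^{-j})$. If $|t_{12}t_{21}|\le r$ with $r\ge1$, then $|t_{11}t_{22}|\le2r$. In each pair, scale the larger entry down to order $\sqrt r$ if it exceeds that size. All four entries are then $O(\sqrt r)$, for some integers $|i|,|j|\le Cn\chi$.

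Put $\rho=e^{-c\lambda^{1/3}n}$. A union bound over $i,j$ in Eq. (14) gives

$$
\mathbb P(|t_{12}t_{21}|\le r)\le C(n\chi)^2r\rho .
$$

We take $r=\rho^{-2/3}$ and use $\eta\|G-G'\|\le2$ to obtain

$$
\mathbb E\,\eta\|(G-G')\delta_o\|\le C(n\chi)^2\rho^{1/3}. \tag{20}
$$

This bound deteriorates only logarithmically as $\eta\to0$, so a crude separation of eigenvalues suffices. We use integrality, as in [19]. Let $\mathcal E_N$ be the set of eigenvalues of all clusters with at most $N$ sites. The difference of two of them is an eigenvalue of an integer symmetric matrix $L_1\otimes1-1\otimes L_2$, of size at most $N^2$ and norm at most $D$. The nonzero eigenvalues of this matrix have a nonzero integer product. Distinct points of $\mathcal E_N$ are therefore at least $D^{-N^2}$ apart.

Except with probability $Cnm^n/N$, the cluster of $o$ has at most $N$ sites within distance $n+1$. On this event there is nothing to prove if $E\ge\max\mathcal E_N$. Otherwise let $E'$ be the midpoint of the consecutive points $e_1\le E<e_2$ of $\mathcal E_N$. Then $E'\ge E/2$, and replacing $E$ by $E'$ changes none of the finite-volume projections. Each of them is given by

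$$
\Pi_{E'}=\frac12-\frac1\pi\int_0^\infty\operatorname{Re}G(E'+i\eta)\,d\eta .
$$

Take $\chi=N^2\log D+N$. For $\eta<e^{-\chi}$ we use $\|G-G'\|\le4D^{N^2}$, and for $\eta>e^\chi$ we use $\|G-G'\|\le2/\eta^2$. These ranges contribute $O(e^{-N})$. In the remaining range we use Eq. (20). Summing over paths gives

$$
\mathbb E\|(\Pi^{(n+1)}_E-\Pi^{(n)}_E)\delta_o\|\le Cm^n\big(n/N+n^2N^6\rho^{1/3}\big).
$$

With $N=\lceil\rho^{-1/21}\rceil$ this is at most $Cn^2m^n\rho^{1/21}$. It decays at the stated rate once $\lambda^{1/3}$ exceeds a large multiple of $\epsilon$.

All but countably many $E$ are almost surely not eigenvalues of $L$. For these $E$, strong convergence of the operators gives $\Pi_E^{(n)}\delta_o\to\Pi_E\delta_o$, and we sum over $n$. Right continuity in $E$ extends the result to every $E\ge\lambda$. ∎

To deduce (b), let $n\ge3$ and $r=\lfloor(n-1)/2\rfloor$. Let $\delta$ be the bound of Lemma 2 at radius $r$; we may assume $\delta\le1$. Let $Z_k$ count the sites of the cluster at distance $k$, and put $N_n=\sum_{k\le n}Z_k$. The branching process variance formula gives $\mathbb EN_n^2\le Cn^3m^{2n}$.

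For a set $I$ of spectral values, let $\Pi_I^{x}$ be the spectral projection in the ball of radius $r$ about $x$. Define

$$
q_x(I)=\|\Pi_I^x\delta_x\|,\qquad e_x(I)=\|(1_I(L)-\Pi_I^x)\delta_x\| .
$$

Cut $(\lambda,\infty)$ at quantiles of the deterministic measure $\bar\mu(I)=\mathbb E[Z_r\,q_o(I)^2]$. For any integer $J\ge1$, this gives at most $J$ points and $J+1$ open intervals, each interval having $\bar\mu(I)\le\mathbb EZ_r/J$. Lemma 2 and its left limits give $\mathbb E\,e_o(I)\le2\delta$ for each of these sets.

Let $y$ be connected to $o$, with $|y|=n$. A cut point contributes at most $e_o$ to $Q_\lambda(o,y)$. An interval contributes at most $q_oq_y+e_o+e_y$. By the symmetry between $o$ and $y$ and the Cauchy–Schwarz inequality, all the terms $e$ together contribute at most $CJ(\delta\,\mathbb EN_n^2)^{1/2}$ to the left side of Eq. (5).

For the other terms we use $(\sum_Iq_oq_y)^2\le\sum_I1_{\{q_o>0\}}q_y^2$, where $I$ runs over the intervals. The balls about $o$ and $y$ are disjoint, and at most $N_r$ intervals have $q_o>0$. Requiring only the parts of the connecting path inside the two balls to be occupied, we get

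$$
\mathbb E\sum_{|y|=n,\ y\leftrightarrow o}\ \sum_I1_{\{q_o(I)>0\}}\,q_y(I)^2
\le C\sum_I\mathbb E[Z_r;\,q_o(I)>0]\,\bar\mu(I)
\le\frac CJ\,\mathbb E[Z_rN_r]\,\mathbb EZ_r .
$$

One more use of the Cauchy–Schwarz inequality gives

$$
\mathbb E\sum_{|y|=n}Q_\lambda(o,y)\le Cn^3m^{2n}\big(J\delta^{1/2}+J^{-1/2}\big).
$$

The choice $J=\lceil\delta^{-1/3}\rceil$ proves Eq. (5) for $\lambda\ge C\epsilon^3$. Pure point spectrum follows from the RAGE theorem [12]. The eigenprojections of the vectors $\delta_x$ form a complete set of modes, and they are bounded by $Q_\lambda(x,\cdot)$. This proves (b).

We now construct the extended modes. The mechanism is the resonant delocalization of Aizenman and Warzel [6], whose criterion was proved for potentials with a density. Here we first obtain a density from the branching itself.

We may discard a null set of $\lambda\in(0,4)$, and assume the following.

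1. The resolvent elements used above almost surely have finite boundary values, and those of $g$ are nonzero.
2. We have $\mathbb E|Y|^{1/2}<\infty$ and $\liminf_n\mathbb E_*\log\Gamma_n<\infty$. This follows from Fubini's theorem and Fatou's lemma, because the weak $L^1$ bound gives $\int_0^4|R_{xy}(\lambda+i0)|^{1/2}d\lambda\le C$ for any resolvent element.
3. Equation (3) holds at $z=\lambda+i0$. Indeed, $\log g$ is a bounded constant plus the Herglotz integral of a density in $[0,1]$. It therefore converges to its boundary value in $L^2(0,4)$, with a deterministic bound on the norm.
4. The matrix $\Phi\tau_\lambda$, of trace $2-\lambda$, is conjugate to an irrational rotation. In particular $\lambda\ne1$.

Suppose that $\theta(\lambda)<\pi/2$, so that $\operatorname{Re}w(\lambda+i0)>0$. The weight that the ray gives to a path $v_1,\dots,v_{n+1}$ is

$$
\kappa\prod_{k=1}^n\frac{\beta_{v_{k+1}}}{S_{v_k}}\le\beta_{v_{n+1}}\psi_n(0)\le\psi_n(0).
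$$

Summing over paths, and using Eq. (13) and Jensen's inequality, we obtain

$$
m^n\,\mathbb E\|h_n\|^{-1}\ \ge\ \mathbb E\kappa\;\mathbb E_*\frac1{\psi_n(0)\|h_n\|}
\ \ge\ c\,\mathbb E\kappa\;e^{\,n\operatorname{Re}w-3\mathbb E_*\log\Gamma_n}. \tag{21}
$$

The left side is thus unbounded in $n$. We assume $\lambda\notin\Sigma$, so that $Y(\lambda+i0)$ is almost surely real, and derive a contradiction. During this argument constants may depend on $\lambda$ and $\epsilon$.

We use a theorem of Li [20, Theorem 1.5]. Suppose that a probability law on $SL_2(\mathbb R)$ has a finite positive moment of the norm, and that its support generates a Zariski dense subgroup. Let $\sigma$ be its stationary measure on $\mathbb R\cup\{\infty\}$. Then there is $\alpha>0$ such that, for every smooth compactly supported $f$ on $\mathbb R$, the Fourier transform of $f\sigma$ is $O(|t|^{-\alpha})$.

Let $\sigma$ be the law of $Y$ for a branch conditioned to be infinite. Singling out its first infinite child branch shows that $\sigma$ is stationary for $\Phi\tau_{\lambda+W}$, where $W$ is the sum of $Y$ over the other children. The moment condition holds by item 2. Both $W=0$ and $W=\lambda/(1-\lambda)$ have positive probability. The generated group therefore contains a nontrivial translation and a map that moves $\infty$, so it is Zariski dense. Li's theorem applies, and in particular $\sigma$ has no atoms.

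Roots with exactly one or exactly two children, all with infinite branches, give

$$
\sigma\ge c\,(\Phi\tau_\lambda)_*\sigma,\qquad \sigma\ge c\,(\Phi\tau_\lambda)_*(\sigma*\sigma). \tag{22}
$$

Suppose that $\sigma$ dominates a nonzero positive measure of compact support in the Sobolev space $H^j(\mathbb R)$. This is true for $j=-1$. Convolve that measure with a nonzero piece $f\sigma$, where $0\le f\le1$. Cut it off smoothly away from the pole of $\Phi\tau_\lambda$, and apply that map. The second inequality in Eq. (22) gives the same property with $j+\alpha$ in place of $j$.

After finitely many steps $j>1/2$, and the density is continuous. Thus $\sigma$ dominates a multiple of Lebesgue measure on an interval. Finitely many images of this interval under the irrational rotation cover the projective line. By the first inequality in Eq. (22), $\sigma$ dominates an everywhere positive density. The same is then true of the law of each $a_k$.

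The lower left entry of $\Phi\tau_{a_2}\Phi$ is $a_2-2$. By the factorization $B=\tau_xJ\tau_y$ used in Lemma 1, the map $(a_1,a_2,a_3)\mapsto h_3$ is a diffeomorphism from $\{a_2\ne2\}$ onto a set of full Haar measure in $SL_2(\mathbb R)$. Hence the law of $h_3$ dominates a bounded, almost everywhere positive density. By convolution, the law of $h_6$ dominates a multiple of Haar measure on every compact set.

Write $h_{n+12}=BhB'$ with independent factors, where $B,B'$ are distributed as $h_6$ and $h$ as $h_n$. Fix a real unit vector $u$. Under Haar measure on $\{\|B'\|\le2\}$, the vector $B'u$ has uniform direction and length at most $2$. The matrix $h$ stretches by at most $2$ on a fraction at least $c/\|h\|$ of all directions. Finally, $B$ shrinks any given vector by a factor greater than $8$ with probability at least $c$. Therefore

$$
\mathbb P(|h_{n+12}u|<\tfrac12)\ge c\,\mathbb E\|h_n\|^{-1}.
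$$

By Eq. (21), we can fix $n$ such that

$$
m^n\inf_{u\in\mathbb R^2,\ |u|=1}\mathbb P(|h_nu|<\tfrac12)\ge2. \tag{23}
$$

Now take $z=\lambda+i\eta$. Put $X_v=\operatorname{Im}Y_v/(1+|Y_v|^2)>0$, and let $u_v$ be the vector $(Y_v,1)^T$ normalized to length one. For $v=v_{n+1}$, Eq. (2) gives $\operatorname{Im}Y_{v_1}\ge|\psi_n|^2\operatorname{Im}Y_v$. By Eq. (12),

$$
X_{v_1}\ge X_v\,/\,|h_nu_v|^2. \tag{24}
$$

Let $q=K^{-2n}/2$, and choose $x_\eta>0$ with $\mathbb P(X>x_\eta)\le q\le\mathbb P(X\ge x_\eta)$. Breaking ties by independent randomness, mark each branch with probability exactly $q$, in such a way that marked branches have $X\ge x_\eta$.

For each of the $K^n$ possible endpoints $v$, let $A_v$ be the event that its path is occupied, its branch is marked, and $|h_nu_v|<1$. By Eq. (24), $A_v$ implies $X_{v_1}>x_\eta$. The matrix $h_n$ is independent of the branch at $v$ and of its mark. Both $h_n$ and $u_v$ converge almost surely to real limits as $\eta\downarrow0$. Equation (23) therefore gives $\sum_v\mathbb P(A_v)\ge2q-o(1)$. Distinct endpoints have independent branches, so $\mathbb P(A_v\cap A_{v'})\le q^2$. Inclusion–exclusion yields

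$$
q\ge\mathbb P(X_{v_1}>x_\eta)\ge2q-K^{2n}q^2-o(1)=\tfrac32q-o(1),
$$

which is impossible. Hence $\lambda\in\Sigma$.

It follows that $\theta\ge\pi/2$ almost everywhere on $(0,4)\setminus\Sigma$. Equation (6) now follows from Eq. (4) at $\mu=\epsilon^3$, with a constant that depends only on $K$. This proves (c), and with it Eq. (7).

It remains to show that the phase cannot skip the range in which extended fractons lie. Fix $\theta_0<\theta_1<\pi/2$ and put $\hat w(\zeta)=w(\epsilon^3\zeta)/\epsilon$. Define

$$
\Psi(x)=\operatorname{Im}\,(e^{-i\theta_0}x)^{\pi/(\theta_1-\theta_0)}\quad\text{for }\theta_0<\arg x<\theta_1,
$$

and $\Psi=0$ elsewhere. This function is continuous and subharmonic on $\mathbb C$. In the sector $|x|\le\operatorname{Re}x/\cos\theta_1$. By Eq. (16), $\Psi\circ\hat w$ is therefore bounded by $C$ and vanishes for $|\zeta|\ge C_1$. It also vanishes on the negative axis.

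Consider the bisecting ray $\zeta=re^{i(\theta_0+\theta_1)/2}$. Equation (17) gives $|\hat w(\zeta)|\asymp|\hat w(-r)|\asymp r$ for $r\le1$, and

$$
0\le\arg\hat w(\zeta)-\arg\zeta\le C\int_0^\infty\frac{r\,\theta(\epsilon^3t)}{(t+r)^2}\,dt .
$$

By Eq. (18) at $\mu=\epsilon^3$, the integral of the right side against $dr/r$ over $(0,1)$ is at most $C$. So for some $r\in[c,1]$ the deviation is less than $(\theta_1-\theta_0)/4$. At this point $\zeta$ we have $\Psi(\hat w(\zeta))\ge c$ and $\operatorname{Im}\zeta\ge c$.

A bounded subharmonic function is at most the Poisson integral of its boundary values. Hence

$$
\int_0^{C_1}\Psi\big(\hat w(t+i0)\big)\,dt\ge c .
$$

Since the integrand is bounded, it exceeds a positive constant on a subset of $[c,C_1]$ of measure at least $c$. On that set $\theta_0<\arg\hat w<\theta_1$ and $\operatorname{Im}\hat w\asymp1$. By (c), almost all the corresponding values $\lambda=\epsilon^3t$ belong to $\Sigma$. This proves (d).

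To summarize, the vibrational mobility edge on the Bethe lattice vanishes as $(p-p_c)^{3/2}$, up to constant factors, and has the same exponent as the fracton–phonon crossover. Two mechanisms fix this scale. Dangling ends of mass $\omega^{-4/3}$ scatter a wave strongly once every $\omega^{-2/3}$ bonds, and they localize it when this distance is much shorter than the backbone links, of length $1/\epsilon$. In the other direction, modes are extended whenever the driven response decays more slowly than the static one, and this remains true past the midpoint of the crossover. We have not shown that $\Sigma$ is a single interval or that $\omega_c/(p-p_c)^{3/2}$ converges. These questions, and the corresponding law on the cubic lattice, are left open.

---

[1] S. Alexander and R. Orbach, J. Phys. (Paris) Lett. **43**, L625 (1982).

[2] T. Nakayama, K. Yakubo, and R. L. Orbach, Rev. Mod. Phys. **66**, 381 (1994).

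[3] J. W. Kantelhardt, A. Bunde, and L. Schweitzer, *Extended Fractons and Localized Phonons on Percolation Clusters*, arXiv:cond-mat/9810140.

[4] H. Kesten, Ann. Inst. H. Poincaré Probab. Statist. **22**, 425 (1986); M. T. Barlow and T. Kumagai, arXiv:math/0503118.

[5] R. van der Hofstad, T. Hulshof, and J. Nagel, arXiv:1804.04396.

[6] M. Aizenman and S. Warzel, J. Eur. Math. Soc. **15**, 1167 (2013).

[7] A. Klein, Adv. Math. **133**, 163 (1998); A. Aggarwal and P. Lopatto, *Mobility Edge for the Anderson Model on the Bethe Lattice*, preprint (2025).

[8] OpenAI, *Pure-Point Spectrum for the Two-Dimensional Anderson Model at Every Positive Disorder* and *Absolutely Continuous Spectrum for Weak-Disorder Anderson Models in Dimensions at Least Three*, preprints (2026), github.com/openai/math.

[9] C. Bordenave, Ann. Henri Poincaré **16**, 2465 (2015); A. Arras and C. Bordenave, Commun. Math. Phys. **403**, 495 (2023).

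[10] S. Becker and I. Oltman, arXiv:2609.38017; see also *Sharp threshold for the emergence of absolutely continuous spectrum in Galton-Watson trees*, arXiv:2612.26946.

[11] R. Lyons and Y. Peres, *Probability on Trees and Networks* (Cambridge University Press, 2016).

[12] M. Aizenman and S. Warzel, *Random Operators* (American Mathematical Society, 2015).

[13] R. Abou-Chacra, P. W. Anderson, and D. J. Thouless, J. Phys. C **6**, 1734 (1973).

[14] R. Lyons, R. Pemantle, and Y. Peres, Ergodic Theory Dynam. Systems **15**, 593 (1995).

[15] S. Lin, arXiv:1707.01811; P. Rousselin, arXiv:1708.06965.

[16] H. Furstenberg, Trans. Amer. Math. Soc. **108**, 377 (1963).

[17] C. Shubin, R. Vakilian, and T. Wolff, Geom. Funct. Anal. **8**, 932 (1998).

[18] N. Aronszajn and W. F. Donoghue, J. Analyse Math. **5**, 321 (1956).

[19] W. Lück, Geom. Funct. Anal. **4**, 455 (1994).

[20] J. Li, *Fourier decay, Renewal theorem and Spectral gaps for random walks on split semisimple Lie groups*, arXiv:1811.06484.
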